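\documentclass[10pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\sl}{\mathfrak{sl}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\rKR}{\overline{\mathrm{KR}}}
\newcommand{\rH}{\overline{H}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}

\title{On higher differentials from HOMFLY-PT homology\\ to $\sl(N)$ link homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $N\ge1$, we construct knots whose spectral sequence from HOMFLY-PT homology to $\sl(N)$ homology has arbitrarily long differentials. We also construct a knot whose HOMFLY-PT homology admits no canceling differential of the predicted degree. This disproves the conjecture of Dunfield, Gukov, and Rasmussen that each $\sl(N)$ homology is obtained from one triply graded theory by a single differential.
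\end{abstract}

\section{Introduction}

Much of what is known about $\sl(N)$ link homology \cite{KR1} takes the form of relations among its variants. For example, Wang \cite{Wan21} shows that for a prime $P$, reduced $\sl(P)$ homology determines unreduced $\sl(P)$ homology in characteristic $P$. The best known conjectural relation concerns the dependence on $N$. Dunfield, Gukov, and Rasmussen \cite{DGR} conjecture that every knot $K$ has a finite-dimensional triply graded homology with differentials $d_N$ of $(a,q,t)$-degree $(-2,2N,-1)$ for $N\ge1$, such that the homology of $d_N$ becomes the reduced $\sl(N)$ homology $\rKR_N(K;\mathbf Q)$ upon setting $a=q^N$. In particular $d_1$ should be \emph{canceling}, meaning that its homology is one-dimensional.

Rasmussen \cite{Ras} proves a weak form of this conjecture. For each $N\ge1$ he constructs a spectral sequence $E_r(N)$ whose first page is the reduced HOMFLY-PT homology $\rH(K)$ of \cite{KR2} and which converges to $\rKR_N(K;\mathbf Q)$. Its differential on the $r$th page has degree $(-2r,2rN,-1)$. The conjecture as stated above would follow if only the first differential could be nonzero. To our knowledge, no knot with a nonzero higher differential has been exhibited. See \cite{Ras,NS,CG} for computations.

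In this paper, we show that there is no bound on the length of these differentials, and that the conjecture is false.

\begin{thm}\label{thm:main}\leavevmode
\begin{enumerate}
\item \emph{Rasmussen's spectral sequences are arbitrarily long}: for all $N\ge1$ and $r\ge1$, there is a knot for which the differential on $E_{r'}(N)$ is nonzero for some $r'\ge r$.
\item \emph{A canceling differential need not exist}: there is a knot $J$ such that for every field $\F$ and every $M\ge3$, there is a bidegree $(i,j)$ with
\[
\dim\rKR_M^{\,i,j}(J;\F)=2,\qquad
\rKR_M^{\,i-1,\,j+2M-2}(J;\F)=0=\rKR_M^{\,i+1,\,j-2M+2}(J;\F).
\]
\end{enumerate}
\end{thm}

\begin{cor}
The conjecture of Dunfield, Gukov, and Rasmussen fails for $J$, for any choice of triply graded theory and differentials.
\end{cor}
\begin{proof}
By finite-dimensionality, $d_M$ would vanish for large $M$, so the triply graded theory would be a regrading of $\rKR_M(J;\mathbf Q)$. On this group $d_1$ would have bidegree $\pm(1,2-2M)$, the sign depending on conventions. Its homology would then have dimension at least two.
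\end{proof}

\begin{rem}
For $N\ge2$, the first statement shows that Rasmussen's first differential does not compute $\sl(N)$ homology. We rule out all other differentials of the same degree only for $N=1$. Our knots are very large, and we do not try to make them small.
\end{rem}

The proof takes place in $\sl(M)$ homology for large $M$, defined with foams as in \cite{RW,Wan21} and deformed over $\F[c]$ by the potential $x^M-cx^N$. In section~\ref{sec:prelim}, we show that the orders of $c$-torsion in this theory are the lengths of the differentials in $E_r(N)$. The first statement of Theorem~\ref{thm:main} then follows from the next proposition, which holds in every characteristic.

\begin{prop}\label{prop:torsion}
For all $N\ge1$ and $r\ge1$, there is a knot $K$ with the following property. For every field $\F$ and all sufficiently large $M$, the reduced homology of $K$ for the potential $x^M-cx^N$ has a direct summand $\F[c]/c^{r'}$ with $r'\ge r$.
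\end{prop}

Our knots are assembled from boxes containing many full twists. In section~\ref{sec:boxes}, we give a presentation of the homology of such a knot in its top homological degree. Generators come from \emph{states}, which assign a number to each box, and each relation changes one box. In section~\ref{sec:knots}, we arrange the boxes in a large two-dimensional grid. Two states then have low quantum degree, and every path between them passes through a state of high degree, as in Peierls' argument for the Ising model. In section~\ref{sec:proof}, we deduce that the difference of the two classes is torsion of high order.

We point out the earlier work closest to ours.
\begin{itemize}
\item Other predictions of \cite{DGR} are true, including the symmetry of $\rH(K)$ (see \cite{GHM}) and a spectral sequence form of the relation to knot Floer homology \cite{BPRW}. Our results do not conflict with these.
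\item Manolescu and Marengon \cite{MM} disprove the knight move conjecture using a full twist on oppositely oriented strands. Their result concerns Lee's spectral sequence, which starts at $\sl(2)$ homology rather than at HOMFLY-PT homology.
\item For Khovanov homology, the identification of a long twist with a Hochschild complex is due to Rozansky \cite{Roz} and Willis \cite{Wil}. Section~\ref{sec:boxes} proves the part of it that we need for $\sl(M)$, uniformly in $M$. Our presentation is a version of the Bar-Natan skein module \cite{AF,Kai}. That long parallel twists approximate an antisymmetrizer is due to Abel and Hogancamp \cite{AH}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

Fix a field $\F$ and integers $M>N\ge1$. Let $R=\F[c]$ with $\deg c=2(M-N)$, and let $w(x)=x^M-cx^N$. The facts listed in sections~\ref{sub:webs} and \ref{sub:tangles} are standard. See \cite{RW,QR,ETW}, or the accounts in \cite[section 2]{Wan21} and \cite[section 2]{Wan22}.

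\subsection{Webs and foams}\label{sub:webs}

The Robert--Wagner evaluation of a closed $\sl(M)$ foam is a symmetric polynomial in $X_1,\ldots,X_M$. We map it to $R$ by setting $\prod_i(x-X_i)=w(x)$. The universal construction then assigns a state space $\cF(\Gamma)$ to each closed web (MOY graph) $\Gamma$. It is a graded free $R$-module whose graded rank is the MOY evaluation of $\Gamma$, and it takes split unions to tensor products. Setting $c=0$ recovers the undeformed theory.

Webs in a disc with fixed boundary form a graded category in which $\Hom(\Gamma,\Gamma')$ is a shift of $\cF(\ov\Gamma\cup\Gamma')$, where the bar denotes reflection. Gluing of webs is functorial. We write $\Gamma\Gamma'$ for $\Gamma$ stacked on top of $\Gamma'$. After adjoining shifts, direct sums, and summands, these categories are Krull--Schmidt. Hence every bounded complex is homotopy equivalent to a unique \emph{minimal} complex, which is one with no contractible summand.

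The dots on an edge labeled $a$ are, up to sign, the coefficients of a monic polynomial of degree $a$. These polynomials multiply at vertices, and each of them divides $w$. The state space of a circle labeled $a$ is the Frobenius algebra $A_a$ generated by the dots subject only to this divisibility, with $1$ in degree $-a(M-a)$. Merging two circles induces multiplication. By neck-cutting, a saddle followed by its reverse is multiplication by $\pm\sum_i y_i\otimes y_i^*$, for dual bases of $A_a$. Every state space is free over the copy of $A_1=R[x]/w$ at an edge labeled $1$.

If $\mu$ merges $a$ edges labeled $1$ into one edge, then the digon $\mu\ov\mu$ is, up to a shift, that edge tensored with $R[x_1,\ldots,x_a]$ over the symmetric polynomials. In particular, it is a sum of shifted copies of the edge.

We recall the state sum of \cite{MOY}. A \emph{coloring} of $\Gamma$ assigns an $a$-element subset of $\{1,\ldots,M\}$ to each edge labeled $a$, compatibly at vertices. The edges containing $i$ form disjoint oriented simple closed curves. Each coloring contributes a power of $q$ to the MOY evaluation. Its exponent is a sum of terms $\pm(M+1-2i)$, one for each curve, and of vertex terms bounded in terms of the labels. So if every coloring has at most $\nu$ curves, then
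\begin{equation}\label{eq:moy}
\cF(\Gamma)\text{ is supported in degrees at least }-M\nu-e(\Gamma),
\end{equation}
where $e(\Gamma)$ does not depend on $M$.

\subsection{Complexes of tangles}\label{sub:tangles}

A labeled oriented tangle diagram $T$ determines a complex of webs $C(T)$. We write $h$ and $q$ for the homological and quantum shifts. When all labels are $1$, we follow the conventions of \cite{Wan21}: a positive crossing occupies homological degrees $-1,0$, a negative crossing occupies degrees $0,1$, and the oriented resolution is in degree $0$. The homotopy type of $C(T)$ is then an isotopy invariant. The \emph{reduced complex} of a knot diagram $D$ is a shift of $C(D)/xC(D)$, where $x$ is the dot at a basepoint. Modulo $c$, it computes $\rKR_M$.

For general labels, we use the following facts.
\begin{itemize}
\item Sliding a vertex past a strand preserves the homotopy type up to an overall shift. A crossing between two edges labeled $1$ that enter a merge is absorbed with a shift. For a negative crossing, the homological part of this shift is $h$.
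\item Corresponding dots on the two sides of a crossing are homotopic.
\item The complex of a negative crossing with labels $a,1$ has two terms. The upper one merges the two strands into one edge and splits it again.
\item One term in the complex of a crossing with labels $N,N$ is the oriented resolution. Each other term has a cross-section with labels $N+i,N-i$ for some $i>0$.
\end{itemize}

A complex $Y$ is an \emph{extension} of $Y'$ and $Y''$ if there is an exact triangle $Y'\to Y\to Y''$. We say that $Y$ is \emph{built from} a collection of complexes if it is obtained from them by finitely many extensions, quantum shifts, and homotopy equivalences. Let $D_+,D_-,D_0$ be a skein triple with labels $1$, and let $D_*$ be the resolution with an edge labeled $2$. Then $C(D_+)$ is built from $C(D_0)$ and $h^{-1}C(D_*)$, while $hC(D_*)$ is built from $hC(D_0)$ and $C(D_-)$. Thus
\begin{equation}\label{eq:skein}
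C(D_+)\text{ is built from }C(D_0),\quad h^{-1}C(D_0),\quad h^{-2}C(D_-).
\end{equation}
Similarly, $C(D_-)$ is built from shifts of $C(D_0)$ and $C(D_+)$.

\subsection{Inverting $c$}

Let $R'=R[c^{-1}]$. The factors $x^N$ and $x^{M-N}-c$ of $w$ are coprime over $R'$. By Hensel's lemma, the homomorphism $A_N\otimes R'\to R'$ that kills the dots is therefore the projection onto a direct factor. Let $\epsilon$ be the idempotent of this factor. The following lemma is a special case of the decomposition of Rose and Wedrich \cite{RoW}.

\begin{lem}\label{lem:lee}
Let $T$ be a tangle diagram with all labels $N$, and let $C(T)^\epsilon$ be the summand of $C(T)\otimes R'$ obtained by placing $\epsilon$ on every edge.
\begin{enumerate}
\item $C(T)^\epsilon$ has a single term, a crossingless diagram with $\epsilon$ on each component. All such objects with the same boundary are isomorphic up to a shift, and have endomorphism ring $R'$.
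\item Up to homotopy equivalence, it suffices to place $\epsilon$ on one edge of each component of $T$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider a term of a crossing other than the oriented resolution. The monic polynomial of its edge labeled $N+i$ divides both $w$ and $x^N\cdot x^N$, so it divides $x^N$. Hence the identity of this term is zero. A circle carrying $\epsilon$ has state space $R'$. A saddle between arcs carrying $\epsilon$ is invertible by neck-cutting, since the Frobenius form is nondegenerate on the factor $R'$. This proves the first statement. If $\epsilon_1,\epsilon_2$ lie on the same component, then the idempotent $\epsilon_1(1-\epsilon_2)=\epsilon_1(\epsilon_1-\epsilon_2)$ is null-homotopic, which proves the second.
\end{proof}

\subsection{Rasmussen's spectral sequence}

In this subsection $\F=\mathbf C$. The complexes above then agree with those defined by equivariant matrix factorizations \cite{Kra,Wu}; see \cite{RoW}.

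We recall the construction of \cite[sections 2--5]{Ras}. To a braid diagram $D$ of a knot $K$ and a polynomial $p$, Rasmussen associates a reduced complex with anticommuting differentials $d_+,d_-,d_v$. Only $d_-$ depends on $p$, and it does so linearly. The homology of $d_++d_-$, with the differential induced by $d_v$, is the reduced complex of $D$ for the potential $p'$.

Let $H^+$ be the homology of $d_+$, and let $\partial_N$ be the map induced on it by $d_-$ when $p'=x^N$. This map raises the quantum grading by $2N$ and lowers the \emph{horizontal} grading, which is bounded, by $1$. The homology of $(H^+,d_v)$ is the finite-dimensional space $\rH(K)$. Rasmussen proves that the homology of $(H^+,\partial_N)$ lies in a single horizontal grading. He defines $E_r(N)$ as the spectral sequence of the double complex $(H^+,d_v,\partial_N)$ that starts with $d_v$.

\begin{prop}\label{prop:rees}
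Fix $K$ and $N$, and let $M$ be sufficiently large. The reduced homology of $K$ for the potential $w$ has a summand $R/c^r$ if and only if the differential on $E_r(N)$ is nonzero.
\end{prop}
\begin{proof}
The complex $(H^+[c],\partial_M-c\partial_N)$ consists of graded free $R$-modules that are bounded below. Modulo $c$, it is exact outside one horizontal grading, so the same holds over $R$ by Nakayama's lemma. Its homology is therefore the homology of $d_++d_-$ for $p'=w$. It follows that the reduced homology of $K$ is the homology of
\[
(H^+[c],\ d_v+\partial_M-c\partial_N).
\]
Choose a homogeneous deformation retraction of $(H^+,d_v)$ onto $\rH(K)$, and transfer the nilpotent perturbation $\partial_M-c\partial_N$ to $\rH(K)[c]$. A term of the transferred differential that involves $\partial_M$ is a power of $c$ times an endomorphism of $\rH(K)$ of quantum degree at least $2M$. For large $M$, all such terms vanish. What remains is the transfer of $-c\partial_N$, so the homology is that of $(H^+[c],d_v-c\partial_N)$. The $c$-Bockstein spectral sequence of this last complex is $E_r(N)$. Hence the number of summands $R/c^r$ is the rank of the differential on the $r$th page.
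\end{proof}

\section{Twist boxes}\label{sec:boxes}

\subsection{A single box}

Consider two or four points on a line, labeled $N$ and alternately oriented. We define webs lying below the line and ending at these points. For two points, $V_0$ is a cup. For four points and $0\le j\le N$, the web $V_j$ joins the pairs $12$ and $34$ by edges labeled $N-j$, and joins the pairs $23$ and $14$ by edges labeled $j$. Thus $V_0$ and $V_N$ are the two crossingless matchings. Let $\mu$ be the web that merges $N$ strands labeled $1$ into each of the points.

A \emph{cup tangle} is a tangle with labels $1$ and no lower endpoints. A tangle is \emph{split} if it has the form $\tau\ov{\tau'}$ for cup tangles $\tau,\tau'$.

\begin{lem}\label{lem:cups}
For every cup tangle $\tau$ that can be composed with $\mu$, the complex $\mu\, C(\tau)$ is built from shifts of the webs $V_j$.
\end{lem}
\begin{proof}
Let $\tau_j$ be the crossingless tangle obtained from $V_j$ by replacing each edge with parallel strands. By the digon relation, $\mu\tau_j$ is a nonzero sum of shifts of $V_j$. We induct on the number of crossings of $\tau$. By \eqref{eq:skein} we may change crossings, so we may assume that the components of $\tau$ are unknotted and lie in separate layers. Closed components then contribute only a free $R$-module. The remaining tangle is determined by its matching and the order of its layers. It is therefore isotopic to some $\tau_j$ followed by a braid within each group of $N$ strands. These braids are absorbed by $\mu$.
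\end{proof}

Let $\Delta$ be the left-handed full twist on strands labeled $1$. Its crossings between oppositely oriented strands are positive.

\begin{lem}\label{lem:decay}
Suppose $m$ strands of $\Delta$ point up and $m$ point down. There are integers $b(n)\to-\infty$, independent of $M$ and $\F$, such that $C(\Delta^n)$ is built from shifts of complexes of split tangles and from complexes supported in homological degrees at most $b(n)$.
\end{lem}
\begin{proof}
A split tangle remains split when composed with any tangle. So composing with a diagram that has $a$ negative crossings increases a bound of this kind by at most $a$. After conjugating by a fixed braid, we may assume that the upward strands come first. Write $\Delta_m$ for this twist and $b_m(n)$ for the bound. The empty tangle is split, so we may take $b_0(n)=-\infty$.

Changing $m^2$ positive crossings of $\Delta_m$ turns it into two negative full twists side by side. That braid has a diagram $\Delta'$ with $2m(m-1)$ crossings. By \eqref{eq:skein}, the complex $C(\Delta_m)$ is built from $h^{-2m^2}C(\Delta')$ and finitely many shifts of complexes of tangles containing a cap below a cup. Each such tangle factors as $TT'$ through the boundary of $\Delta_{m-1}$, and $\Delta_m^nTT'$ is isotopic to $T\Delta_{m-1}^nT'$. Hence we may take
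\[
b_m(n+1)=\max\bigl(b_m(n)-2m,\ b_{m-1}(n)+a_m\bigr)
\]
for a constant $a_m$. By induction on $m$, this tends to $-\infty$.
\end{proof}

From now on, fix $n$ so that $b(n)\le-3$ for both of the lower boundaries of $\mu$. This choice depends only on $N$. Let $X$ be the minimal complex of $n$ left-handed full twists on our two or four strands labeled $N$. By sliding vertices, we may shift $X$ so that $X\mu\simeq\mu\, C(\Delta^n)$.

\begin{prop}\label{prop:box}
There are homotopy equivalences $\iota_j\colon V_j\to XV_j$ of bidegree zero. The complex $X$ is supported in homological degrees at most $0$. Its terms in degrees $0,-1,-2$ are summands of sums of shifts of the webs $V_i\ov V_j$.
\end{prop}
\begin{proof}
Since $\Delta^n\tau_j$ is isotopic to $\tau_j$, we have $X\mu\tau_j\simeq\mu\tau_j$. The Krull--Schmidt property gives $XV_j\simeq V_j$. Next, $\mu\, C(\Delta^n)\ov\mu\simeq X\mu\ov\mu$ is a sum of quantum shifts of $X$. By Lemmas~\ref{lem:cups} and \ref{lem:decay}, every term of $X$ in degree at least $-2$ has the stated form.

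Bending foams gives a natural isomorphism
\begin{equation}\label{eq:bend}
\Hom(V_i\ov V_j,X)\cong\Hom(V_i,XV_j)
\end{equation}
up to a quantum shift, and the right side has homology only in degree $0$. If the top degree $t$ of $X$ were positive, the inclusion of $X^t$ into $X$ would thus be null-homotopic. The differential into $X^t$ would then be a split surjection, contradicting minimality.
\end{proof}

Let $\mathcal A=\End(\bigoplus_jV_j)$. By the split union formula, $\End(\bigoplus_{i,j}V_i\ov V_j)=\mathcal A\otimes\mathcal A^{\mathrm{op}}$. The sum of the complexes \eqref{eq:bend} is therefore a complex of $\mathcal A$-bimodules whose top three terms are projective. Its homology $\mathcal B$ lies in degree $0$. Since $X$ is invertible, the maps $\iota_j$ identify $\mathcal B$ with $\mathcal A$, where one of the two actions is twisted by a graded automorphism. This automorphism fixes the identity of each $V_j$. It also fixes the dots at boundary points, because they slide through $X$.

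\subsection{Diagrams with several boxes}

A \emph{box diagram} is an oriented diagram with no crossings outside of some disjoint rectangles. Each rectangle contains $n$ left-handed full twists on two or four alternately oriented strands. Let $J$ be a box diagram of a knot, labeled $N$. We shift $C(J)$ so that it is equivalent to the complex obtained by placing $X$ in every box.

Placing a web $V_i\ov V_j$ in each box gives a closed web. Let $\mathcal M$ be the sum of the state spaces of all these webs. It is a bimodule over the tensor product of the algebras $\mathcal A$ of the boxes. By Proposition~\ref{prop:box}, $C(J)$ has no homology in positive degrees. In degrees $0,-1,-2$, it is the tensor product of $\mathcal M$ with the beginning of a projective resolution of $\bigotimes\mathcal B$. We may use the normalized bar resolution instead, which gives the following description.

\begin{cor}\label{cor:bar}
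The groups $H^0(C(J))$ and $H^{-1}(C(J))$ are computed by the following \emph{bar complex}. A chain consists of a sequence of morphisms
\[
V_{j_0}\to V_{j_1}\to\cdots\to V_{j_l}\qquad(l\ge0)
\]
for each box, taken modulo multiples of identities, and an element in the state space of the web with $V_{j_0}\ov V_{j_l}$ in each box. Its homological degree is minus the total number of morphisms. The differential is a signed sum of three kinds of terms: apply a first morphism to its cup, compose two adjacent morphisms, or apply a last morphism to its cap after twisting it by the automorphism above.

The same holds after dividing by $c$ and by the dots at a basepoint outside the boxes.\qed
\end{cor}

A \emph{state} $s$ is a choice of one web $V_j$ for each box. Let $\Gamma_s$ be the closed web with $V_j\ov V_j$ in each box. Fix a basepoint outside the boxes, and let $S$ be the quotient of $H^0(C(J))$ by the images of the dots there. Then $S$ is the quotient of $\bigoplus_s\cF(\Gamma_s)$ by these images and by relations
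\begin{equation}\label{eq:rel}
u=u',\qquad u\in\cF(\Gamma_s),\quad u'\in\cF(\Gamma_{s'}),
\end{equation}
in which $s$ and $s'$ differ in at most one box.

A state is \emph{pure} if it uses only $V_0$ and $V_N$. In that case $\Gamma_s$ is a union of circles, and we let $f_s\in S$ be the class of $1\otimes\cdots\otimes1$.

\begin{lem}\label{lem:rankone}
The $R$-module $S$ has rank one, and $f_s$ is not torsion for any pure state $s$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:lee}, $S\otimes R'=H^0(C(J)^\epsilon)$, and this has rank at most one. The map $\cF(\Gamma_s)\to S$ is induced by the chain maps $V_j\ov V_j\to X$ that correspond to $\iota_j$ under \eqref{eq:bend}. For $j\in\{0,N\}$, the equivalence $\iota_j$ is nonzero on $\epsilon$-summands, so the same is true of the corresponding chain map. Nonzero homogeneous elements of $R'$ are units, so by Lemma~\ref{lem:lee} that chain map is an equivalence on $\epsilon$-summands. Gluing gives an equivalence $\cF(\Gamma_s)^\epsilon\to C(J)^\epsilon$, and it sends $\epsilon\otimes\cdots\otimes\epsilon$ to the image of $f_s$.
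\end{proof}

\subsection{Removing the label}

\begin{prop}\label{prop:cable}
There is a cable $K$ of $J$, labeled $1$ and independent of $M$ and $\F$, with the following property. For large $M$, the top nonzero reduced homology group of $K$ is a nonzero sum of shifted copies of $S$.
\end{prop}
\begin{proof}
For a knot labeled $1$, the complex is bounded and free over $A_1$. So the top reduced homology is the top unreduced homology modulo $x$. If $N=1$, we may therefore take $K=J$. Assume $N\ge2$.

Let $B$ be the web that merges $N$ strands labeled $1$ into one edge and splits it again. A braid-like web on $N$ strands that contains $B$ is a sum of shifts of $B$. We claim that the negative half twist on $N$ strands is equivalent to a complex in degrees at most $\binom N2$ whose term in that degree is a sum of shifts of $B$. Write it as the half twist on $N-1$ strands together with one strand crossing the others. Only the top term of the smaller half twist can contribute in degree $\binom N2$. By induction, this term passes through an edge labeled $N-1$. Sliding vertices leaves one negative crossing with labels $N-1,1$, and its upper term gives $B$. This proves the claim.

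Suppose the blackboard $N$-cable of the diagram $J$ has $a$ crossings. Choose $m$ with $2m\ge a+2$. Let $\beta$ be the product of $2m$ negative half twists and $\sigma_1^{-1}\cdots\sigma_{N-1}^{-1}$, and let $\ell$ be its length. Inserting $\beta$ into the cable gives a knot $K$. Let $Y$ be the minimal complex of $\beta$. It lies in degrees at most $\ell$, and $Y^\ell\ne0$ because $YB$ is equivalent to a quantum shift of $h^\ell B$. By the claim, $Y^t$ is a sum of shifts of $B$ for $t>\ell-2m$.

By the digon relation, $\End(B)$ is generated over $R$ by the upper dots $x_i$ and the lower dots $x_i'$. The entries of the differential $Y^{\ell-1}\to Y^\ell$ have positive degree by minimality. Their degrees are bounded in terms of $\ell$, since the terms of $Y$ are summands of resolutions of $\beta$. For large $M$ these degrees are less than $\deg c$, so the entries lie in the ideal generated by the $x_i$ and $x_i'$.

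Write $K(\Gamma)$ for the complex of the cable with a web $\Gamma$ in place of $\beta$. Sliding the merge of $B$ around the knot shows that the top homology of $K(B)$, say in degree $d$, is $H^0(C(J))$ tensored with $R[x_1,\ldots,x_N]$ over the symmetric polynomials. The dot $x_i'$ acts on it as $x_i$.

All the complexes $K(\Gamma)$ lie in a common interval of length $a$. Hence the terms $Y^t$ with $t\le\ell-2m$ contribute to $C(K)$ only in degrees at most $\ell+d-2$. The top homology of $C(K)$ is therefore
\[
Z=\operatorname{coker}\bigl(H^d(K(Y^{\ell-1}))\to H^d(K(Y^\ell))\bigr).
\]
Since $K$ is a knot, all the $x_i$ act equally on $Z$. So $Z/x_1Z$ is the quotient of $H^d(K(Y^\ell))$ by $x_1,\ldots,x_N$. This is one copy of $S$ for each copy of $B$ in $Y^\ell$.
\end{proof}

\section{The knots $J_k$}\label{sec:knots}

Let $k\ge5$ be odd. Divide the surface of the cube $[0,k]^3$ into $6k^2$ unit squares, and let $G$ be the dual graph. It is a $4$-valent graph on the sphere with $12k^2$ edges. Its faces correspond to lattice points, and we color them black and white by the parity of the coordinate sum. A reflection of the cube exchanges the colors, so there are $3k^2+1$ faces of each color. The eight corners give triangular faces, all other faces are quadrilaterals, and every cycle of length at most $4$ bounds a face. Orient $G$ as the boundary of the black faces.

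Tile the surface by dominoes so that no domino contains two squares at the same corner of the cube. For example, group the sides of the cube into three $k\times2k$ rectangles. In each, tile the third row of length $2k$ along its length, and tile the other rows in pairs.

For each domino $\{v,v'\}$, draw an arc from $v$ to $v'$ beside the edge $vv'$, on its white side. A neighborhood of this arc is a rectangle. The four edges at $v$ meet one end of it, and the four edges at $v'$ meet the other. Their orientations alternate along each end and match across the rectangle, so we may make the rectangle a box with four strands. This gives a box diagram of a link.

If the link has several components, then two adjacent strands of some box lie on different components, because $G$ is connected. Join them by a short band just outside the box, and place a box with two strands on the band. Repeating this gives a box diagram $J_k$ of a knot.

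Placing $V_0\ov V_0$ in a box with two strands simply cuts its band. So each web appearing in $\mathcal M$ is obtained from $G$ by replacing each vertex $v$ by a web $V_{j_v}$. Here an edge labeled $j_v$ runs along each white corner at $v$, and an edge labeled $N-j_v$ runs along each black corner. Let $U=\{v\mid j_v\ne0\}$, and let $\partial U$ be the set of edges of $G$ with exactly one end in $U$. The two pure states with $j_v\equiv0$ and $j_v\equiv N$ are the \emph{ground states}. Each has $3k^2+1$ circles. Put $\nu_0=N(3k^2+1)$.

\begin{lem}\label{lem:count}
Every coloring of such a web has at most $\nu_0+N-|\partial U|/20$ curves.
\end{lem}
\begin{proof}
The curves give $\nu$ closed trails in $G$ that together cover each edge $N$ times. At most $8N$ of them have length $3$, and those that do not bound faces have length at least $5$. If all the curves through an edge $vv'$ bound faces, then the number bounding the white face equals both $j_v$ and $j_{v'}$. So the curves that do not bound faces have total length at least $|\partial U|$. Summing the length minus $4$ over all curves gives
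\[
12k^2N-4\nu\ \ge\ -8N+|\partial U|/5.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:iso}
If $|\partial U|=b<k$, then $U$ or its complement has at most $6b^2$ elements.
\end{lem}
\begin{proof}
On a side of the cube, at most $b$ rows and $b$ columns contain an edge of $\partial U$. Each remaining row meets each remaining column, so they all lie in $U$ or all lie in its complement. They cover all but at most $b^2$ squares of the side. Two adjacent sides are crossed by $k$ disjoint strips, one of which contains no edge of $\partial U$. So the same alternative holds on all six sides.
\end{proof}

When $N=1$, each of these webs is a union of circles. Its \emph{deficit} $\delta$ is $\nu_0$ minus the number of circles.

\begin{lem}\label{lem:deficit}
Let $N=1$ and $k>10^4$. Every web other than the two ground states has $\delta\ge1$. If $\delta=1$, then the web differs from a ground state either at exactly one square, or at exactly the three squares around a corner of the cube.
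\end{lem}
\begin{proof}
Suppose $\delta\le1$. Then $|\partial U|\le40$ by Lemma~\ref{lem:count}. By Lemma~\ref{lem:iso} and the symmetry between the colors, we may assume $|U|\le9600$.

Form the plane graph whose vertices are the black lattice points and whose edges are the black diagonals of the squares in $U$. The circles of the web bound a neighborhood of this graph. So a component with $v$ vertices, $e$ edges, and $f$ faces contributes $v-f=e+2-2f$ to $\delta$. An isolated vertex contributes $0$, and a single edge or a triangle contributes $1$.

The graph is simple, and a triangle of black diagonals must consist of the three diagonals around a white corner of the cube. No component is large enough to contain two of these. In any other component, all faces therefore have length at least $4$, except possibly one of length $3$. Then $2e\ge4f-1$, so $e\ge2f$ and the component contributes at least $2$.
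\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Proposition~\ref{prop:torsion}]
Take $J=J_k$ with $k\ge40(N+2r+1)$. By Proposition~\ref{prop:cable}, it suffices to find, for large $M$, a torsion element of $S$ that is not killed by $c^{r-1}$.

Let $f,f'\in S$ be the classes of the ground states with $j_v\equiv0$ and $j_v\equiv N$. Both have degree $d_0=-\nu_0(M-N)$. By Lemma~\ref{lem:rankone}, there is a homogeneous $R$-linear map $\lambda\colon S\to R'$ whose kernel is the torsion submodule, with $\lambda(f)=1$ and $\lambda(f')\in\F^\times$. Rescale $f'$ so that $\lambda(f')=1$. Then $f-f'$ is torsion.

Let $t=(3k^2-1)/2$, and consider a state $s$ in which exactly $t$ of the $3k^2$ dominoes have $j\ne0$. Then $U$ and its complement both have at least $3k^2-1$ elements, so $|\partial U|\ge k/2$ by Lemma~\ref{lem:iso}. By Lemma~\ref{lem:count}, every coloring of $\Gamma_s$ has at most $\nu_0-2r-1$ curves. There are finitely many states, and they do not depend on $M$. So for large $M$, \eqref{eq:moy} shows that $\cF(\Gamma_s)$ is supported in degrees at least $d_0+r\deg c$. Thus
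\begin{equation}\label{eq:barrier}
\lambda(\cF(\Gamma_s))\subseteq c^rR.
\end{equation}

Call a state \emph{small} if at most $t$ dominoes have $j\ne0$. Define
\[
\phi\colon\bigoplus_s\cF(\Gamma_s)\to R'/c^rR
\]
to be $\lambda$ on the summands of small states and zero on the others. Like $\lambda$, it kills the images of the dots at the basepoint. It clearly respects a relation \eqref{eq:rel} if both states are small or if neither is. If only $s$ is small, then exactly $t$ of its dominoes have $j\ne0$, and $\phi$ vanishes on both sides by \eqref{eq:barrier}. Hence $\phi$ descends to $S$. Since $\phi(f-f')=1$, we have $c^{r-1}(f-f')\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first statement follows from Propositions~\ref{prop:torsion} and \ref{prop:rees}.

For the second, let $N=1$ and $J=J_k$ with $k>10^4$. Set $c=0$, and set the dot at the basepoint equal to zero. Up to an overall shift, $\rKR_M(J;\F)$ vanishes in positive homological degrees, and the bar complex of Corollary~\ref{cor:bar} computes it in degrees $0$ and $-1$. Let $d_0$ be the lowest quantum degree of a ground state. We show that $H^0$ has dimension $2$ in degree $d_0$, and that $H^{-1}$ vanishes in degree $d_0+2M-2$.

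A morphism between $V_0$ and $V_1$ has degree at least $M-1$, with equality only for multiples of the saddle. An endomorphism has positive degree modulo the identity. Consider a chain whose web has deficit $\delta$, and in which $m$ morphisms go between different objects. Its degree is at least
\begin{equation}\label{eq:deg}
d_0+(M-1)(\delta+m).
\end{equation}
Equality forces all of its morphisms to be saddles and its state space element to be $1\otimes\cdots\otimes1$, up to scalars. Changing one vertex changes the number of circles by one, so $\delta\equiv|U|\equiv m\pmod 2$.

The chains with $\delta+m=0$ span a subcomplex $P$. By Lemma~\ref{lem:deficit}, it is the sum of two subcomplexes, one for each ground state. All other chains have $\delta+m\ge2$. In particular, the only chains of degree $d_0$ are the two ground state generators, which proves the claim about $H^0$. Let $Q$ be the quotient of the bar complex by $P$. It remains to show that $H^{-1}(P)$ and $H^{-1}(Q)$ vanish in degree $d_0+2M-2$.

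We first treat $P$. Fix a ground state and let $A=\F[x]/x^M$. Form a graph with a vertex for each circle and an edge for each arc of each cup $V_j$. This edge joins the circle through the arc to the circle through its mirror image in $\ov V_j$. The graph is connected because $J$ is a knot. The endomorphisms of $V_j$ are generated by boundary dots, so the twisting automorphism plays no role here. Our summand of $P$ is thus obtained by placing $A$ at each vertex, except for $A/x=\F$ at the basepoint, and applying $-\otimes^L_{A\otimes A}A$ for each edge.

Do this first along a spanning tree, starting from the basepoint. Each step removes one copy of $A$, and we are left with $\F$. Each remaining edge contributes a tensor factor $\Tor^{A\otimes A}_*(\F,A)$. The kernel of $A\otimes A\to A$ is generated by $x\otimes1-1\otimes x$, so $\Tor_1$ lies in degree $2$. Hence $H^{-1}(P)$ lies in degree $d_0+2$, which differs from $d_0+2M-2$ because $M\ge3$.

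We now treat $Q$. In degree $d_0+2M-2$, it has a basis of the chains with $\delta+m=2$ for which equality holds in \eqref{eq:deg}. Such a chain has homological degree $-m$. If $m=1$, then $\delta=1$ and the cup differs from the cap in exactly one box. The three squares at a corner of the cube lie in three different dominoes. So by Lemma~\ref{lem:deficit}, the web differs from a ground state at exactly one square. There are thus two basis elements of homological degree $-1$ for each pair of a ground state and a domino.

The differential of either one has two terms. One returns to the ground state and lies in $P$. The other changes the second square of the domino. The resulting web has deficit $2$, since its deficit is even and positive. So this saddle merges two circles, and the term is a nonzero multiple of a basis element. Different pairs give different basis elements. Hence the cycles of homological degree $-1$ form a direct sum of lines, one for each pair.

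Each pair also gives a chain with $\delta=0$ and $m=2$, consisting of a saddle and its reverse in the box of the domino. The middle term of its differential lies in $P$. The two outer terms are merges, so they are nonzero multiples of the two basis elements above. Each of our lines therefore consists of boundaries, and $H^{-1}(Q)$ vanishes in degree $d_0+2M-2$.
\end{proof}

\end{document}
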